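\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\vu}{\bm{u}}
\newcommand{\vv}{\bm{v}}
\newcommand{\vphi}{\bm{\varphi}}
\newcommand{\vPsi}{\bm{\Psi}}
\newcommand{\vPhi}{\bm{\Phi}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Horizontal convection with Navier boundary condition:\\
Rossby's one-fifth law at large Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}
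\maketitle

\begin{abstract}
We consider a Boussinesq fluid in a cylinder of dimension two or three, driven by a non-constant temperature on its base, where the velocity satisfies the Navier condition with friction $\alpha\in[0,\infty]$. In the no-slip case, and more generally for $\alpha\ge\Ra^{1/5}$, we prove that every Leray--Hopf solution satisfies $c\,\Ra^{1/5}\le\Nus\le C\,\Ra^{1/5}$ when $\Ra^{2/5}\le\Pra\le\infty$. This is the law proposed by Rossby in 1965. The bounds known before were $c\le\Nus\le C\,\Ra^{1/3}$. For $\Pra\ge\Ra^{3/5}$ we also obtain $c\,\Ra^{1/5}\le\Nus\le C\,\Ra^{3/10}$ with constants independent of $\alpha$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$, let $D$ be a bounded Lipschitz domain of $\R^{d-1}$ or a flat torus of dimension $d-1$, and let $\Omega=D\times(0,1)$. We write $(x,z)$ for the points of $\Omega$, $\Gamma_0=D\times\{0\}$ for its base and $\Gamma_1$ for the rest of its boundary. The subject of this paper is the Boussinesq system
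\begin{equation}\label{B}
\begin{cases}
\dfrac1{\Pra}\left(\partial_t\vu+\vu\cdot\nabla\vu\right)-\Delta\vu+\nabla\pi=\Ra\,T\bm e_z,\quad \dv\vu=0&\text{in }\Omega,\\[2mm]
\partial_tT+\vu\cdot\nabla T-\Delta T=0&\text{in }\Omega,
\end{cases}
\end{equation}
for a velocity $\vu=(\vv,w)$ with vertical component $w$, a pressure $\pi$ and a temperature $T$. The parameters $\Ra$ and $\Pra$ are the Rayleigh and Prandtl numbers. For $\Pra=\infty$ the first line is the stationary Stokes system.

The fluid is both heated and cooled through its base. Given a non-empty open set $\Sigma\subseteq D$ and a Lipschitz function $T_b:D\to[0,1]$ which is not constant on $\Sigma$, we impose
\begin{equation}\label{Tbc}
T=T_b\ \text{ on }\Sigma\times\{0\},\qquad \partial_{\bm n}T=0\ \text{ elsewhere on }\partial\Omega .
\end{equation}
The usual choices are $\Sigma=D$, or two separated plates held at the temperatures $0$ and $1$. The velocity satisfies
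\begin{equation}\label{Nbc}
\vu=\bm 0\ \text{ on }\Gamma_1,\qquad w=0,\quad \partial_z\vv=\alpha\vv\ \text{ on }\Gamma_0 .
\end{equation}
The condition on $\Gamma_0$ is Navier's law for a flat wall with friction coefficient $\alpha\ge0$. The base is stress-free if $\alpha=0$, and $\alpha=\infty$ stands for the no-slip condition.

This problem is called \textit{horizontal convection}. Turned upside down, it is the simplest model of an ocean driven by the temperature differences along its surface (see the survey \cite{HG}). For very viscous fluids it arises in glass furnaces and in the mantle of the Earth \cite{CHL}. Its strength is measured by the \textit{Nusselt number} $\Nus$, the time average of $\int_\Omega|\nabla T|^2$ (see \cite{PY,SKB,RCLY}; we omit the division by the value for a fluid at rest, which is a fixed constant). For long averaging times, $\Nus$ is proportional to the mean horizontal heat flux if $T_b$ is linear, and it is the heat flux from one plate to the other in the case of two plates. In 1965, on the basis of experiments in a tank with a rigid base and of a boundary layer argument, Rossby \cite{Rossby} proposed that the heat is carried in a layer of thickness $\Ra^{-1/5}$, at a speed $\Ra^{2/5}$, so that
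\begin{equation}\label{law}
\Nus\sim\Ra^{1/5}.
\end{equation}

Let us recall what is known about \eqref{law}. At infinite Prandtl number, it is supported by the computations and formal asymptotics of Chiu-Webster, Hinch and Lister \cite{CHL}. Its range of validity has been debated, however, because the flow becomes unsteady as $\Ra$ grows. The theory of Shishkina, Grossmann and Lohse \cite{SGL} contains regimes with the exponents $1/6$ and $1/4$ at large $\Pra$, as well as an ultimate regime with the exponent $1/3$ (see also \cite{SL}). The exponent $1/4$ was observed numerically, at moderate Prandtl numbers, by Shishkina and Wagner \cite{SW}. Rigorous results are few. Paparella and Young \cite{PY} showed that the mean viscous dissipation is at most $C\,\Ra$. From this, Siggers, Kerswell and Balmforth \cite{SKB} derived the bound $\Nus\le C\,\Ra^{1/3}$; see also Winters and Young \cite{WY}. Rocha, Bossy, Llewellyn Smith and Young \cite{RBLY} lowered the constant and found that the exponent $1/3$ is attained in the underlying variational problem. We know of no smaller exponent valid for all solutions, even for $\Pra=\infty$, and of no lower bound that grows with $\Ra$.

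More has been done for Rayleigh--B\'enard convection, where the fluid is heated from below and cooled from above. Between no-slip plates, $\Nus\le C\,\Ra^{1/3}$ holds up to logarithms for $\Pra=\infty$ (Constantin and Doering \cite{CD}) and for $\Pra\gtrsim\Ra^{1/3}$ (Choffrut, Nobili and Otto \cite{CNO}). Navier and stress-free plates are treated in \cite{DNN,Seis,DJLW}. All of these are upper bounds. No growing lower bound can hold for every solution of that problem, since the fluid may stay at rest.

In this work we prove \eqref{law}, from above and from below, for $\Pra\ge\Ra^{2/5}$. The result applies to every weak solution, steady or not, provided the slip length $1/\alpha$ does not exceed the thickness of Rossby's layer. We also recover the thickness and the speed that he predicted, and we give bounds which are uniform with respect to $\alpha$.

In seeking such bounds we follow the study of the Stokes system with Navier condition by Acevedo, Amrouche, Conca and Ghosh \cite[Section 6.2]{AACG}. Their estimates are independent of $\alpha$ because they rest on a Caccioppoli inequality. The equation is tested with a cut-off multiple of the velocity, the pressure is handled by solving a divergence equation, and the friction enters only through its sign. An argument of Calder\'on--Zygmund type, due to Shen, then takes them beyond $L^2$. Our argument resembles the Caccioppoli computation read in the opposite direction. Here the dissipation is already known to be small, by \cite{PY}, and we use it to bound the localized work of the force, which for buoyancy is a heat flux. The cut-off lives in a very thin layer, so we solve the divergence equation in the horizontal variables only (Lemma \ref{field}). At finite Prandtl number the inertial stress is controlled only in $L^1$, and we pair it with the bounded part of a Calder\'on--Zygmund decomposition of the test field. This last device is the solenoidal Lipschitz truncation of \cite{BDF,BDS}.

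Two questions are not settled here. At fixed $\Pra$ and $\Ra\to\infty$, our upper bound still has the exponent $1/3$ and our lower bound does not grow. For a stress-free base, a gap remains between the exponents $1/5$ and $3/10$.

\section{Main results}

Throughout the paper we assume that
\[
1\le\Ra<\infty,\qquad 1\le\Pra\le\infty,
\]
and that either $\alpha\in L^2(\Gamma_0)$ is non-negative or $\alpha\equiv\infty$. We set
\[
\alpha_*=\operatorname*{ess\,inf}_{\Gamma_0}\alpha,\qquad \ell=\min\{1,1/\alpha_*\}\in[0,1].
\]
The pair $(\vu,T)$ is any weak solution of \eqref{B}--\eqref{Nbc} in the sense of Definition \ref{weak}, with initial data $\vu_0\in\bm L^2(\Omega)$ and $0\le T_0\le1$. We fix an arbitrary time
\begin{equation}\label{tstar}
t\ge t_*:=1+\frac{\|\vu_0\|_{\bm L^2(\Omega)}^2}{\Pra\,\Ra}
\end{equation}
and define
\[
\av f=\frac1t\int_0^tf(s)\,ds,\qquad
\Nus=\av{\int_\Omega|\nabla T|^2},\qquad
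E(s)=\int_\Omega|\nabla\vu(s)|^2+\int_{\Gamma_0}\alpha|\vv(s)|^2 .
\]
Boundary integrals containing $\alpha$ are omitted if $\alpha\equiv\infty$. The positive constants $c,C$ depend only on $D$, $\Sigma$ and $T_b$. In particular they do not depend on $\Ra$, $\Pra$, $\alpha$, $t$ or the solution, so all the bounds below also hold for the upper and lower limits as $t\to\infty$.

Our first theorem is the law \eqref{law}. It includes the cases $\alpha\equiv\infty$ and $\Pra=\infty$.

\begin{theorem}[{\bf Rossby's law}]\label{T1}
If $\alpha_*\ge\Ra^{1/5}$ and $\Pra\ge\Ra^{2/5}$, then
\[
c\,\Ra^{1/5}\le\Nus\le C\,\Ra^{1/5}.
\]
\end{theorem}

To describe the boundary layer, we fix once and for all a function
\begin{equation}\label{b}
b\in C_c^\infty(\Sigma)\quad\text{with}\quad\int_Db=0,\quad\int_Db\,T_b=1,
\end{equation}
which exists because $T_b$ is not constant on $\Sigma$. The continuous function
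\[
\Theta(z)=\av{\int_Db(x)\,T(x,z,\cdot)\,dx}
\]
measures how much of the imposed temperature contrast survives at height $z$, and $\Theta(0)=1$. The thickness $\delta$ of the thermal layer is the first height at which $\Theta=1/2$, with $\delta=1$ if there is none. We also write $S_h=D\times(0,h)$.

\begin{theorem}[{\bf Thickness, speed and dissipation}]\label{T2}
There is $A=A(D,\Sigma,T_b)\ge1$ with the following property. If $\Ra\ge A^5$, $\alpha_*\ge\Ra^{1/5}$ and $\Pra\ge A^3\Ra^{2/5}$, then, with $h=A\,\Ra^{-1/5}$:\\[1mm]
{\bf (i)} $c\,\Ra^{-1/5}\le\delta\le C\,\Ra^{-1/5}$;\\[1mm]
{\bf (ii)} $c\,\Ra^{2/5}\le h^{-1}\av{\int_{S_h}|\vv|}\le C\,\Ra^{2/5}$;\\[1mm]
{\bf (iii)} $c\,\Ra\le\av E\le C\,\Ra$.
\end{theorem}

Part (iii) shows that the bound of Paparella and Young is of the right order for every solution in this range. For smaller Prandtl numbers we have the following.

\begin{theorem}[{\bf No-slip base}]\label{T3}
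If $\alpha\equiv\infty$, then for every $\Pra\ge1$,
\[
c\min\{\Ra^{1/5},\Pra\}\le\Nus\le C\left(\Ra^{1/5}+\Big(\frac{\Ra}{\Pra}\Big)^{1/3}\right).
\]
\end{theorem}

For $\Pra=1$ the upper bound has the order found in \cite{SKB}, and it is $o(\Ra^{1/3})$ whenever $\Pra$ and $\Ra$ both tend to infinity. The last result requires no lower bound on the friction.

\begin{theorem}[{\bf Estimates uniform in the friction}]\label{T4}
If $\Pra\ge\Ra^{3/5}$, then for every $\alpha$,
\[
c\,\Ra^{1/5}\le\Nus\le C\left(\Ra^{1/5}+\ell^{1/2}\Ra^{3/10}\right)\le 2C\,\Ra^{3/10}.
\]
\end{theorem}

These four theorems follow from an upper and a lower estimate in a layer of arbitrary height. We prove the upper estimate first for Stokes flow (Theorem \ref{upS}) and then with inertia (Theorem \ref{upNS}). The lower estimate is Theorem \ref{low}. The height is chosen in Section \ref{limit}.

\section{Notations and preliminary results}

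Bold letters denote vector fields and their spaces, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. The operators $\nabla_x$ and $\dv_x$ act on the horizontal variables. When $D$ is a torus, $H^k_0(D)$ and $C_c^\infty(D)$ mean $H^k(D)$ and $C^\infty(D)$. We use the spaces
\begin{align*}
\bm V&=\{\vphi\in\bm H^1(\Omega);\ \dv\vphi=0,\ \vphi=\bm0\text{ on }\Gamma_1,\ \varphi_z=0\text{ on }\Gamma_0\},\\
W&=\{\xi\in H^1(\Omega);\ \xi=0\text{ on }\Sigma\times\{0\}\},
\end{align*}
where $\varphi_z=\vphi\cdot\bm e_z$. If $\alpha\equiv\infty$, the elements of $\bm V$ are required to vanish on $\Gamma_0$ as well.

\begin{definition}\label{weak}
A pair $(\vu,T)$ is a \textit{weak solution} if the following holds for every $t>0$.

\noindent{\bf (i)} $\vu\in L^2(0,t;\bm V)$ and, if $\Pra<\infty$, $\vu$ is weakly continuous in $\bm L^2(\Omega)$ with $\vu(0)=\vu_0$. For every Lipschitz map $\vphi:[0,t]\to\bm V$,
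\begin{equation}\label{mom}
\begin{aligned}
\Ra\int_0^t\!\!\int_\Omega T\varphi_z={}&\int_0^t\!\!\int_\Omega\nabla\vu:\nabla\vphi+\int_0^t\!\!\int_{\Gamma_0}\alpha\,\vu\cdot\vphi\\
&+\frac1{\Pra}\Big[\int_\Omega\vu\cdot\vphi\Big]_0^t-\frac1{\Pra}\int_0^t\!\!\int_\Omega\left(\vu\cdot\partial_s\vphi+\vu\otimes\vu:\nabla\vphi\right).
\end{aligned}
\end{equation}
{\bf (ii)} The energy inequality holds:
\begin{equation}\label{energy}
\frac{\|\vu(t)\|_2^2}{2\Pra}+\int_0^tE\le\frac{\|\vu_0\|_2^2}{2\Pra}+\Ra\int_0^t\!\!\int_\Omega wT .
\end{equation}
{\bf (iii)} $0\le T\le1$, $T-T_b\in L^2(0,t;W)\cap H^1(0,t;W')$, $T(0)=T_0$ and, for almost every time,
\begin{equation}\label{heat}
(\partial_sT,\xi)_{W'\times W}=\int_\Omega(T\vu-\nabla T)\cdot\nabla\xi\qquad\forall\,\xi\in W.
\end{equation}
The terms containing $1/\Pra$ are absent if $\Pra=\infty$.
\end{definition}

These are the usual Leray--Hopf solutions, the bounds on $T$ being the maximum principle. No further regularity, and no local energy inequality, will be used.

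We start with the estimate of Paparella and Young \cite{PY}, on a finite time interval.

\begin{lemma}\label{diss}
Under the condition \eqref{tstar},
\begin{equation}\label{PY}
\av E+\frac{\|\vu(t)\|_2^2+\|\vu_0\|_2^2}{\Pra\;t}\le C\,\Ra .
\end{equation}
\end{lemma}

\begin{proof}
Taking $\xi=z$ in \eqref{heat} and using $0\le T\le 1$ and $t\ge1$, we get
\[
\av{\int_\Omega wT}=\frac1t\Big[\int_\Omega zT\Big]_0^t+\av{\int_D\left(T|_{z=1}-T|_{z=0}\right)}\le2|D|.
\]
Moreover $\|\vu_0\|_2^2/(\Pra\,t)\le\Ra$ by \eqref{tstar}. It remains to divide \eqref{energy} by $t$.
\end{proof}

From now on $h\in(0,1]$ is a parameter, and
\[
\kappa=\kappa(h)=(1+\ell/h)^{1/2}.
\]
All our test fields will vanish on $\Gamma_0$. Thus the friction enters only through the sign of the boundary term in $E$ and through the next lemma.

\begin{lemma}\label{layer}
For almost every time,
\begin{equation}\label{hardy}
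\|w\|_{L^2(S_h)}\le hE^{1/2},\qquad
\|\vu\|_{\bm L^2(S_h)}\le C\kappa hE^{1/2},\qquad
\|\vv\|_{\bm L^1(S_h)}\le C\kappa h^{3/2}E^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality holds because $w=0$ on $\Gamma_0$. Since $\vv=\bm0$ at $z=1$, we have $\int_{\Gamma_0}|\vv|^2\le\|\partial_z\vv\|_2^2\le E$. We also have $\int_{\Gamma_0}|\vv|^2\le E/\alpha_*$ when $\alpha_*>0$. Hence
\[
\int_{S_h}|\vv|^2\le2h\int_{\Gamma_0}|\vv|^2+2h^2\|\partial_z\vv\|_2^2\le2h(\ell+h)E=2\kappa^2h^2E .
\]
This gives the second inequality, and the third follows by the Cauchy--Schwarz inequality.
\end{proof}

We need a right inverse of the horizontal divergence which is bounded at three levels of regularity.

\begin{proposition}\label{bog}
There is a bounded linear operator $\mathcal B:L^2(D)\to\bm H_0^1(D)$ such that $\dv_x\mathcal Bf=f$ whenever $\int_Df=0$. It maps $C_c^\infty(D)$ into $\bm C_c^\infty(D)$, it is bounded from $H^1_0(D)$ to $\bm H_0^2(D)$, and
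\begin{equation}\label{neg}
\|\mathcal B\dv_x\bm F\|_{\bm L^2(D)}\le C\|\bm F\|_{\bm L^2(D)}\qquad\forall\,\bm F\in\bm H^1_0(D).
\end{equation}
\end{proposition}

For a planar Lipschitz domain, $\mathcal B$ is the Bogovski\u{\i} operator and the statement is contained in \cite[Theorem 2.5]{GHH}. That theorem gives boundedness from $H^k_0(D)$ to $\bm H_0^{k+1}(D)$ for $k=-1,0,1$, where $H_0^{-1}(D)$ is the dual of $H^1(D)$. The case $k=-1$ yields \eqref{neg}. On a torus we take $\nabla_x\Delta_x^{-1}$, and on an interval the primitive vanishing at the left end. In these two cases the operator is applied to $f-\eta\int_Df$, where, here and below, $\eta\in C_c^\infty(D)$ is a fixed function with $\int_D\eta=1$.

Finally we localize the Nusselt number. Fix a non-negative $\rho_1\in C_c^\infty(0,1)$ of integral one and let $\rho(z)=h^{-1}\rho_1(z/h)$, so that
\begin{equation}\label{rho}
\int_0^h\rho=1,\qquad|\rho^{(k)}|\le Ch^{-1-k}\quad(k=0,1,2).
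\end{equation}
The operator
\[
\mathcal Rf=T_bf-\eta\int_DT_bf
\]
is bounded on $L^2(D)$ and on $H^1_0(D)$, and its values have mean zero. Letting it act at each height and each time, we set
\begin{equation}\label{g}
g=\mathcal R(\rho w),\qquad \bm U(x,z)=\int_0^z\vv(x,z')\,dz' .
\end{equation}
The boundary conditions and $\dv\vu=0$ give
\begin{equation}\label{U}
\bm U(\cdot,z)\in\bm H_0^1(D),\qquad w=-\dv_x\bm U .
\end{equation}

\begin{lemma}\label{loc}
For every $h\in(0,1]$,
\begin{equation}\label{Nuloc}
\Nus\le\frac Ch+C\av{\|\vv\|_{\bm L^1(S_h)}}+2\av{\int_\Omega Tg}.
\end{equation}
\end{lemma}

\begin{proof}
As in the background method used in \cite{SKB}, we subtract an extension of the boundary data supported near the base. Let $\zeta(z)=\int_z^1\rho$ and $T_h=T_b(x)\zeta(z)$. Then $T_h$ vanishes outside $S_h$, $\|\nabla T_h\|_2^2\le C/h$, and $T-T_h$ takes its values in $W$. We use $\xi=T-T_h$ in \eqref{heat}. Since $\int_\Omega T\vu\cdot\nabla T=0$,
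\[
\frac12\frac{d}{ds}\|T-T_h\|_2^2+\|\nabla T\|_2^2
=\int_\Omega\nabla T\cdot\nabla T_h-\int_\Omega\zeta\,T\,\vv\cdot\nabla_xT_b+\int_\Omega\rho\,T_b\,wT .
\]
The first term on the right is at most $\frac12\|\nabla T\|_2^2+C/h$, and the second is at most $C\|\vv\|_{\bm L^1(S_h)}$. By \eqref{U}, for $z<h$,
\[
\Big|\int_DT_b\,w\,dx\Big|=\Big|\int_D\nabla_xT_b\cdot\bm U\,dx\Big|\le C\|\vv\|_{\bm L^1(S_h)} .
\]
Therefore the third term differs from $\int_\Omega Tg$ by at most $C\|\vv\|_{\bm L^1(S_h)}$. We conclude by averaging over $(0,t)$, since $|T-T_h|\le1$ and $t\ge1$.
\end{proof}

\section{Stokes flow: infinite Prandtl number}

In this section we estimate the last term of \eqref{Nuloc} in the absence of inertia.

\begin{theorem}[{\bf Upper estimate for Stokes flow}]\label{upS}
If $\Pra=\infty$, then for every $h\in(0,1]$,
\[
\Nus\le C\left(\frac\kappa h+\av{\|\vv\|_{\bm L^1(S_h)}}\right).
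\]
\end{theorem}

\begin{remark}
The inequality $|T|\le1$ and Lemmas \ref{diss} and \ref{layer} alone give $\av{\int_\Omega Tg}\le C(h\,\Ra)^{1/2}$. With $h=\Ra^{-1/3}$, this is the bound of \cite{SKB}. The gain in Theorem \ref{upS} comes from the momentum equation.
\end{remark}

The proof uses the following substitute for the Caccioppoli test function $\rho\,T_b\,\vu$. The lemma is purely kinematic and holds for every $\Pra$.

\begin{lemma}[{\bf Solenoidal test field in a thin layer}]\label{field}
For almost every time, the horizontal field $\vPsi=-\mathcal Bg$ belongs to $\bm H_0^2(S_h)$, the function $g=-\dv_x\vPsi$ belongs to $H^1_0(S_h)$, and
\begin{equation}\label{Psi}
\|\nabla g\|_2\le\frac ChE^{1/2},\qquad\|\nabla^2\vPsi\|_2\le\frac{C\kappa}hE^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf (i) Horizontal and mixed derivatives.} The function $\rho w$ belongs to $H_0^1(S_h)$, and $\|\rho w\|_{H^1(\Omega)}\le Ch^{-1}E^{1/2}$ by \eqref{hardy} and \eqref{rho}. Since $\mathcal R$ commutes with $\partial_z$, the same is true of $g$. As $g$ has mean zero at each height, $\dv_x\vPsi=-g$. Proposition \ref{bog} then gives
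\[
\|\vPsi\|_{L^2(0,h;\bm H_0^2(D))}+\|\partial_z\vPsi\|_{L^2(0,h;\bm H^1_0(D))}\le Ch^{-1}E^{1/2}.
\]

{\bf (ii) Second vertical derivative.} We have no bound on $\partial_z^2w$ in $L^2$, so we use that $w$ is a horizontal divergence. For $\bm F\in\bm H_0^1(D)$,
\[
\mathcal R\dv_x\bm F=\dv_x(T_b\bm F)-\nabla_xT_b\cdot\bm F+\eta\int_D\nabla_xT_b\cdot\bm F .
\]
By \eqref{neg}, $\mathcal B\mathcal R\dv_x$ therefore extends to a bounded operator $\mathcal C$ on $\bm L^2(D)$. By \eqref{U}, $\vPsi=\mathcal C(\rho\bm U)$, whence
\[
\partial_z^2\vPsi=\mathcal C\left(\rho\,\partial_z\vv+2\rho'\vv+\rho''\bm U\right).
\]
Since $\|\bm U\|_{\bm L^2(S_h)}\le h\|\vv\|_{\bm L^2(S_h)}$, we deduce from \eqref{hardy} and \eqref{rho} that
\[
\|\partial_z^2\vPsi\|_2\le Ch^{-1}\|\partial_z\vv\|_2+Ch^{-2}\|\vv\|_{\bm L^2(S_h)}\le C\kappa h^{-1}E^{1/2}.
\]
Finally, $\vPsi$ vanishes for $z$ near $0$ and $h$. Its extension by zero outside $S_h$ is thus of class $H^2$, that is, $\vPsi\in\bm H^2_0(S_h)$.
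\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{upS}]
For almost every time, $\vu$ is a weak solution of the Stokes system with force $\Ra\,T\bm e_z$. The field $\vphi=(\partial_z\vPsi,-\dv_x\vPsi)$ is solenoidal, belongs to $\bm H_0^1(\Omega)$ and has vertical component $g$. Hence
\[
\Ra\int_\Omega Tg=\int_\Omega\nabla\vu:\nabla\vphi\le\frac{C\kappa}hE .
\]
By \eqref{PY}, $\av{\int_\Omega Tg}\le C\kappa/h$, and the result follows from Lemma \ref{loc}.
\end{proof}

\section{Navier--Stokes flow: finite Prandtl number}

\subsection{Upper estimate}

Inertia adds one term to the estimate of Theorem \ref{upS}.

\begin{theorem}[{\bf Upper estimate with inertia}]\label{upNS}
For $1\le\Pra\le\infty$ and every $h\in(0,1]$,
\begin{equation}\label{up}
\Nus\le C\left(\frac\kappa h+\av{\|\vv\|_{\bm L^1(S_h)}}+\kappa^2\Big(\frac{h\,\Ra}{\Pra}\Big)^{1/2}\right).
\end{equation}
\end{theorem}

The test field of the previous section cannot be used in \eqref{mom}, because we control neither its time derivative nor the product of its gradient with $\vu\otimes\vu$. We shall average its potential over short time intervals and then truncate it. Truncating a potential in order to preserve the divergence constraint is an idea of Breit, Diening and Schwarzacher \cite{BDS}. We give the proof of the version we need, since the constants must not depend on $h$.

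\begin{lemma}[{\bf Calder\'on--Zygmund decomposition}]\label{CZ}
Let $\Psi\in H_0^2(S_h)$ and $\lambda>0$. There exists $\Phi\in H_0^2(S_h)$ such that
\[
\|\nabla^2\Phi\|_\infty\le C\lambda,\qquad
\|\nabla^2\Phi\|_2\le C\|\nabla^2\Psi\|_2,\qquad
\|\nabla(\Psi-\Phi)\|_1\le\frac{Ch}\lambda\|\nabla^2\Psi\|_2^2,
\]
where $C$ depends only on $D$.
\end{lemma}

\begin{proof}
The Poincar\'e inequality in $z$ gives $\|\Psi\|_{H^2(S_h)}\le C\|\nabla^2\Psi\|_2$. If $D$ is a torus, a fixed finite partition of unity in $x$ therefore reduces the lemma to the case where $D$ is a ball. So we assume $D\subset\R^{d-1}$ and extend $\Psi$ by zero to $\R^d$. The complement of $S_h$ is the union of two half-spaces and of $(\R^{d-1}\setminus D)\times\R$. Consequently
\begin{equation}\label{dens}
|B(y,r)\setminus S_h|\ge c\,r^d\qquad\text{for all }y\notin S_h,\ r>0,
\end{equation}
with $c$ depending only on $D$.

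{\bf (i) Construction.} Let $M$ be the Hardy--Littlewood maximal operator. The set $O=\{M|\nabla^2\Psi|>\lambda\}$ is open, and
\begin{equation}\label{O}
|O|\le C\lambda^{-2}\|\nabla^2\Psi\|_2^2 .
\end{equation}
Take a Whitney covering of $O$ by balls $B_j=B(y_j,r_j)$ of bounded overlap, with $16r_j=\operatorname{dist}(y_j,\R^d\setminus O)$. Take also a partition of unity $\psi_j\in C_c^\infty(B_j)$ on $O$ with $|\nabla^k\psi_j|\le Cr_j^{-k}$ for $k\le2$. If $B_i$ meets $B_j$, then $r_i\le\frac{17}{15}r_j$, and so $B_i\subset4B_j$.

If $B_j\subset S_h$, let $P_j$ be the affine function such that $\Psi-P_j$ and its gradient have mean zero on $4B_j$. Otherwise let $P_j=0$; in this case $\Psi$ and $\nabla\Psi$ vanish on a fixed proportion of $4B_j$, by \eqref{dens}. In both cases two applications of the Poincar\'e inequality give
\begin{equation}\label{Pj}
\sum_{k=0}^2r_j^{k-2}\int_{4B_j}|\nabla^k(\Psi-P_j)|\le C\int_{4B_j}|\nabla^2\Psi|\le C\lambda|B_j|.
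\end{equation}
The last inequality holds because $17B_j$ contains a point outside $O$. We define
\[
\Phi=\Psi-\sum_j\psi_j(\Psi-P_j).
\]
The radii are bounded, so the series converges in $W^{2,1}(\R^d)$ by \eqref{O} and \eqref{Pj}. Each of its terms vanishes outside $S_h$.

{\bf (ii) Estimates.} Summing \eqref{Pj}, we get $\|\nabla^2(\Psi-\Phi)\|_1\le C\lambda|O|$. The third estimate follows from \eqref{O} and the Poincar\'e inequality in $z$. Almost everywhere outside $O$, we have $|\nabla^2\Phi|=|\nabla^2\Psi|\le\lambda$. On a ball $B_i$, we have $\Phi=\sum_j\psi_jP_j$, and hence
\[
\nabla^2\Phi=\sum_j\nabla^2\big(\psi_j(P_j-P_i)\big).
\]
If $B_j$ meets $B_i$, then \eqref{Pj} shows that the mean of $|P_j-P_i|$ on $B_i$ is at most $C\lambda r_i^2$. Since $P_j-P_i$ is affine, $|P_j-P_i|+r_i|\nabla(P_j-P_i)|\le C\lambda r_i^2$ on $B_i$. This proves the first estimate. Lastly, $\|\nabla^2\Phi\|_2^2\le\|\nabla^2\Psi\|_2^2+C\lambda^2|O|$, which gives the second. As $\Phi\in H^2(\R^d)$ vanishes outside $S_h$, it belongs to $H_0^2(S_h)$.
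\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{upNS}]
By Theorem \ref{upS} we may assume $\Pra<\infty$.

{\bf (i) The test field.} Let $\tau_0=(h/(\Pra\,\Ra))^{1/2}$ be the free-fall time across the layer. Since $\tau_0\le1\le t$, there is an integer $N\ge2$ such that $\tau=t/N$ lies in $[\tau_0/3,\tau_0]$. We put
\[
\lambda=\frac1{h\tau},\qquad K=\frac{\kappa\,\Ra^{1/2}}h,\qquad
\chi_n(s)=\left(1-\left|\frac s\tau-n\right|\right)_+\quad(1\le n\le N-1).
\]
The functions $\chi_n$ are supported in $[0,t]$ and have integral $\tau$. Their sum $\chi$ satisfies $0\le\chi\le1$, and $\chi=1$ on $[\tau,t-\tau]$. With $\vPsi$ as in Lemma \ref{field}, define
\[
\vPsi_n=\frac1\tau\int_0^t\chi_n\vPsi\,ds,\qquad g_n=\frac1\tau\int_0^t\chi_n\,g\,ds=-\dv_x\vPsi_n .
\]
Jensen's inequality, \eqref{Psi} and \eqref{PY} yield
\begin{equation}\label{sum}
\frac\tau t\sum_n\|\nabla^2\vPsi_n\|_2^2\le\av{\|\nabla^2\vPsi\|_2^2}\le CK^2 .
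\end{equation}
Let $\vPhi_n$ be obtained by applying Lemma \ref{CZ} to each component of $\vPsi_n$, and set
\[
\vphi=\sum_n\chi_n(s)\left(\partial_z\vPhi_n,\,-\dv_x\vPhi_n\right).
\]
This is a Lipschitz map from $[0,t]$ to $\bm V\cap\bm H_0^1(\Omega)$. It vanishes outside $S_h$, and at $s=0$ and $s=t$. At most two of the $\chi_n$ are non-zero at any time, $|\chi_n'|\le1/\tau$, and $\|\nabla\vPhi_n\|_2\le h\|\nabla^2\vPhi_n\|_2$. Hence
\begin{equation}\label{phi}
|\nabla\vphi|\le C\lambda,\qquad\av{\|\nabla\vphi\|_2^2}\le CK^2,\qquad\av{\|\partial_s\vphi\|_2^2}\le\frac{Ch^2K^2}{\tau^2}.
\end{equation}
We now decompose
\[
g=\varphi_z-\sum_n\chi_n\dv_x(\vPsi_n-\vPhi_n)+\sum_n\chi_n(g-g_n)+(1-\chi)g,
\]
and write accordingly $\av{\int_\Omega Tg}=I_1+I_2+I_3+I_4$. We shall use that, by \eqref{PY}, \eqref{hardy} and \eqref{Psi},
\begin{equation}\label{ug}
\av{\|\vu\|^2_{\bm L^2(S_h)}}\le C\kappa^2h^2\Ra,\qquad\av{\|\nabla g\|_2^2}\le Ch^{-2}\Ra .
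\end{equation}

{\bf (ii) The main term.} We insert $\vphi$ in \eqref{mom}. The friction term and the terms at $s=0,t$ vanish. By \eqref{PY}, \eqref{phi} and \eqref{ug},
\[
|I_1|\le\frac{CK}{\Ra^{1/2}}+\frac C{\Pra\,\Ra}\left(\kappa h\,\Ra^{1/2}\,\frac{hK}\tau+\lambda\kappa^2h^2\Ra\right)
\le\frac{C\kappa}h+\frac{C\kappa^2h}{\tau\,\Pra}.
\]

{\bf (iii) The truncation error.} Since $|T|\le1$, Lemma \ref{CZ} and \eqref{sum} give
\[
|I_2|\le\frac{C\tau}t\sum_n\|\nabla(\vPsi_n-\vPhi_n)\|_1\le\frac{ChK^2}\lambda=C\kappa^2\tau\,\Ra .
\]

{\bf (iv) The averaging error.} We move the time difference from $g$ to $T$. By the definition of $g_n$ and an exchange of the two time variables,
\[
I_3=\frac1{t\tau}\sum_n\int_0^t\!\!\int_0^t\chi_n(s)\chi_n(s')\int_\Omega\big(T(s)-T(s')\big)g(s)\;ds'\,ds .
\]
Only the pairs with $|s-s'|\le2\tau$ contribute. Let $F=\|\vu\|_{\bm L^2(S_h)}+\|\nabla T\|_2$ on $(0,t)$, and $F=0$ elsewhere. For almost every $s$, the function $g(s)\in H^1_0(S_h)$ may be used in \eqref{heat} as a test function independent of time. This gives
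\[
\Big|\int_\Omega\big(T(s)-T(s')\big)g(s)\Big|\le\|\nabla g(s)\|_2\int_{s-2\tau}^{s+2\tau}F .
\]
By the Cauchy--Schwarz inequality, Young's convolution inequality and \eqref{ug},
\begin{align*}
|I_3|\le4\tau\av{\|\nabla g\|_2^2}^{1/2}\av{F^2}^{1/2}
&\le\frac{C\tau\,\Ra^{1/2}}h\left(\kappa h\,\Ra^{1/2}+\Nus^{1/2}\right)\\
&\le C\kappa\tau\,\Ra+\frac14\Nus+\frac{C\tau^2\Ra}{h^2}.
\end{align*}
The last term is at most $C/(h\,\Pra)\le C/h$.

{\bf (v) Conclusion.} The function $1-\chi$ vanishes outside a subset of $[0,t]$ of measure $2\tau$, and $\|g\|_1\le Ch\|\nabla g\|_2$. Therefore, by \eqref{ug} and $t\ge1$,
\[
|I_4|\le(2\tau/t)^{1/2}\av{\|g\|_1^2}^{1/2}\le C(\tau\,\Ra)^{1/2}\le C(1+\tau\,\Ra).
\]
By the choice of $\tau$, both $\tau\,\Ra$ and $h/(\tau\,\Pra)$ are at most $3(h\,\Ra/\Pra)^{1/2}$. Adding the four estimates, we obtain
\[
\av{\int_\Omega Tg}\le\frac14\Nus+\frac{C\kappa}h+C\kappa^2\Big(\frac{h\,\Ra}{\Pra}\Big)^{1/2}.
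\]
We insert this in \eqref{Nuloc} and absorb the finite quantity $\frac12\Nus$ in the left-hand side.
\end{proof}

\subsection{Lower estimate}

A horizontal temperature contrast exerts a torque on the fluid. Since the dissipation is limited by \eqref{PY}, this torque can be balanced only in a thin layer. The next theorem makes this precise. Its proof covers Stokes flow as well.

\begin{theorem}[{\bf Decay of the temperature contrast}]\label{low}
There is $A_0=A_0(D,\Sigma,T_b)\ge1$ such that, for $1\le\Pra\le\infty$, the following holds. If $h\in(0,1]$ satisfies
\begin{equation}\label{hcond}
h\ge A_0\,\Ra^{-1/5}\qquad\text{and}\qquad h\ge A_0\,\frac{\kappa(h)}{\Pra},
\end{equation}
then
\begin{equation}\label{delta}
\frac c{\Nus}\le\delta\le h .
\end{equation}
Moreover, $\Nus\ge c$ for all values of the parameters.
\end{theorem}

\begin{proof}
{\bf (i)} With $b$ as in \eqref{b}, let $\bm a=-\mathcal Bb\in\bm C_c^\infty(D)$ and $\vphi=(\rho'\bm a,\rho\,b)$. This field is smooth, solenoidal, independent of time and compactly supported in $S_h$. By \eqref{rho},
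\[
\|\vphi\|_2\le Ch^{-3/2},\qquad\|\nabla\vphi\|_2\le Ch^{-5/2},\qquad
|\vu\otimes\vu:\nabla\vphi|\le Ch^{-3}|w||\vv|+Ch^{-2}|\vu|^2 .
\]
Lemma \ref{layer} and the inequality $\kappa\le2/h$ show that
\[
\int_\Omega|\vu\otimes\vu:\nabla\vphi|\le C\Big(\frac\kappa h+\kappa^2\Big)E\le\frac{C\kappa}hE .
\]
We insert $\vphi$ in \eqref{mom}, divide by $t\,\Ra$ and use \eqref{PY}. As $\av{\int_\Omega T\varphi_z}=\int_0^h\rho\,\Theta$, we find
\[
\Big|\int_0^h\rho\,\Theta\,dz\Big|
\le\frac C{\Ra^{1/2}h^{5/2}}+\frac C{(\Pra\,\Ra\,t)^{1/2}h^{3/2}}+\frac{C\kappa}{h\,\Pra}
\le C\left(A_0^{-5/2}+A_0^{-1}\right).
\]
We fix $A_0$ so large that the right-hand side is smaller than $1/2$. Since $\rho$ is a probability density, $\Theta$ takes a value smaller than $1/2$ in $(0,h)$. Thus $\delta\le h$ and $\Theta(\delta)=1/2$. Consequently,
\[
\frac12=\Theta(0)-\Theta(\delta)=-\av{\int_{S_\delta}b\,\partial_zT}\le C(\delta\,\Nus)^{1/2},
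\]
and \eqref{delta} is proved.

{\bf (ii)} Let $\overline T$ be the mean of $T$ in $\Omega$. By \eqref{b} and the trace and Poincar\'e inequalities,
\[
1=\int_Db\,\big(T|_{z=0}-\overline T\big)\le C\|\nabla T\|_2
\]
for almost every time. Hence $\Nus\ge c$.
\end{proof}

\section{Limiting cases}\label{limit}

It remains to choose $h$ according to the size of the friction. By \eqref{PY} and \eqref{hardy}, Theorem \ref{upNS} implies that for every $h\in(0,1]$,
\begin{equation}\label{master}
\Nus\le C\left(\frac\kappa h+\kappa\,h^{3/2}\Ra^{1/2}+\kappa^2\Big(\frac{h\,\Ra}{\Pra}\Big)^{1/2}\right).
\end{equation}

\subsection{Arbitrarily small friction}

\begin{proposition}\label{general}
Let $\sigma=(1+\ell\,\Ra^{1/5})^{1/2}$. For all $\alpha$ and all $\Pra\ge1$,
\begin{equation}\label{gen}
c\min\Big\{\Ra^{1/5},\frac{\Pra}\sigma\Big\}\le\Nus\le C\left(\sigma\,\Ra^{1/5}+\frac{\sigma^2\,\Ra^{2/5}}{\Pra^{1/2}}\right).
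\end{equation}
\end{proposition}

\begin{proof}
The upper bound is \eqref{master} with $h=\Ra^{-1/5}$, for which $\kappa=\sigma$. For the lower bound, let $h=A_0\max\{\Ra^{-1/5},\sigma/\Pra\}$. If $h\le1$, then $\kappa(h)\le\sigma$, so \eqref{hcond} holds and Theorem \ref{low} gives $\Nus\ge c/h$. If $h>1$, the same inequality follows from $\Nus\ge c$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T4}]
Since $\ell\le1$, we have $\sigma\le\sqrt2\,\Ra^{1/10}$. For $\Pra\ge\Ra^{3/5}$, this gives $\Pra/\sigma\ge\Ra^{1/5}/\sqrt2$ and $\sigma^2\Ra^{2/5}\Pra^{-1/2}\le\sqrt2\,\sigma\,\Ra^{1/5}$. The theorem follows from \eqref{gen} and $\sigma\le1+\ell^{1/2}\Ra^{1/10}$.
\end{proof}

\subsection{Large friction and the no-slip condition}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
If $\alpha_*\ge\Ra^{1/5}$, then $\sigma\le\sqrt2$. For $\Pra\ge\Ra^{2/5}$, both sides of \eqref{gen} are then comparable to $\Ra^{1/5}$.
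\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Let $A\ge\sqrt2A_0$, to be fixed below, and $h=A\,\Ra^{-1/5}$. The hypotheses give $h\le1$ and $\kappa(h)\le\sqrt2$, and \eqref{hcond} holds. Part (i) follows from \eqref{delta} and the upper bound of Theorem \ref{T1}.

Next, $\Pra\ge A^3\Ra^{2/5}$ implies $(h\,\Ra/\Pra)^{1/2}\le A^{-1}\Ra^{1/5}$. The lower bound of Theorem \ref{T1} and \eqref{up} therefore give
\[
c_1\Ra^{1/5}\le\Nus\le\frac{C_1}A\,\Ra^{1/5}+C_1\av{\|\vv\|_{\bm L^1(S_h)}},
\]
with $c_1,C_1$ independent of $A$. We fix $A=\max\{\sqrt2A_0,2C_1/c_1\}$. Then, by \eqref{hardy} and \eqref{PY},
\[
c\,\Ra^{1/5}\le\av{\|\vv\|_{\bm L^1(S_h)}}\le C\,\Ra^{-3/10}\av E^{1/2}\le C\,\Ra^{1/5}.
\]
This chain of inequalities contains both (ii) and (iii).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Here $\ell=0$, so $\kappa=\sigma=1$. The lower bound is that of \eqref{gen}. For the upper bound, we take $h=\min\{\Ra^{-1/5},(\Pra/\Ra)^{1/3}\}$ in \eqref{master}. Each of the three terms is then at most $1/h$.
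\end{proof}

\begin{remark}
{\bf 1.} The tangential condition on the lid $z=1$ was used only to obtain $\int_{\Gamma_0}|\vv|^2\le E$ in Lemma \ref{layer}, and this also follows from $\alpha_*\ge1$. Theorems \ref{T1}, \ref{T2} and \ref{T3} therefore remain true for a lid with any non-negative friction, in particular for a stress-free one.

{\bf 2.} The viscous term was used only through the energy inequality and the bound $\|\nabla\vu\|_2\|\nabla\vphi\|_2$. By Korn's inequality on $\bm V$, the results thus extend to any measurable viscosity lying between two positive constants, for instance one that depends on the temperature. In that case $c$, $C$ and $A$ also depend on these two constants.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AACG} P.~Acevedo, C.~Amrouche, C.~Conca and A.~Ghosh. Stokes and Navier--Stokes equations with Navier boundary condition. arXiv preprint, May 2018.

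\bibitem{BDF} D.~Breit, L.~Diening and M.~Fuchs. Solenoidal Lipschitz truncation and applications in fluid mechanics. \textit{J. Differential Equations}, 253:1910--1942, 2012.

\bibitem{BDS} D.~Breit, L.~Diening and S.~Schwarzacher. Solenoidal Lipschitz truncation for parabolic PDEs. \textit{Math. Models Methods Appl. Sci.}, 23:2671--2700, 2013.

\bibitem{CHL} S.~Chiu-Webster, E.~J. Hinch and J.~R. Lister. Very viscous horizontal convection. \textit{J. Fluid Mech.}, 611:395--426, 2008.

\bibitem{CNO} A.~Choffrut, C.~Nobili and F.~Otto. Upper bounds on Nusselt number at finite Prandtl number. \textit{J. Differential Equations}, 260:3860--3880, 2016.

\bibitem{CD} P.~Constantin and C.~R. Doering. Infinite Prandtl number convection. \textit{J. Stat. Phys.}, 94:159--172, 1999.

\bibitem{DJLW} Z.~Ding, X.~Jin, H.~Li and B.~Wen. Rigorous $\Ra^{2/5}$ bound on heat transport in stress-free Rayleigh--B\'enard convection. arXiv:2612.03184, 2026.

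\bibitem{DNN} T.~D. Drivas, H.~Q. Nguyen and C.~Nobili. Bounds on heat flux for Rayleigh--B\'enard convection between Navier-slip fixed-temperature boundaries. \textit{Philos. Trans. Roy. Soc. A}, 380:20210025, 2022.

\bibitem{GHH} M.~Gei{\ss}ert, H.~Heck and M.~Hieber. On the equation $\dv u=g$ and Bogovski\u{\i}'s operator in Sobolev spaces of negative order. In \textit{Partial Differential Equations and Functional Analysis}, Oper. Theory Adv. Appl. 168, pages 113--121. Birkh\"auser, 2006.

\bibitem{HG} G.~O. Hughes and R.~W. Griffiths. Horizontal convection. \textit{Annu. Rev. Fluid Mech.}, 40:185--208, 2008.

\bibitem{PY} F.~Paparella and W.~R. Young. Horizontal convection is non-turbulent. \textit{J. Fluid Mech.}, 466:205--214, 2002.

\bibitem{RBLY} C.~B. Rocha, T.~Bossy, S.~G. Llewellyn Smith and W.~R. Young. Improved bounds on horizontal convection. \textit{J. Fluid Mech.}, 883:A41, 2020.

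\bibitem{RCLY} C.~B. Rocha, N.~C. Constantinou, S.~G. Llewellyn Smith and W.~R. Young. The Nusselt numbers of horizontal convection. \textit{J. Fluid Mech.}, 894:A24, 2020.

\bibitem{Rossby} H.~T. Rossby. On thermal convection driven by non-uniform heating from below: an experimental study. \textit{Deep-Sea Res.}, 12:9--16, 1965.

\bibitem{Seis} C.~Seis. Infinite Prandtl number convection with Navier-slip boundary conditions. arXiv:2504.11051, 2025.

\bibitem{SGL} O.~Shishkina, S.~Grossmann and D.~Lohse. Heat and momentum transport scalings in horizontal convection. \textit{Geophys. Res. Lett.}, 43:1219--1225, 2016.

\bibitem{SL} O.~Shishkina and D.~Lohse. Ultimate regimes in horizontal and internally heated convection. arXiv:2604.08164, 2026.

\bibitem{SW} O.~Shishkina and S.~Wagner. Prandtl-number dependence of heat transport in laminar horizontal convection. \textit{Phys. Rev. Lett.}, 116:024302, 2016.

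\bibitem{SKB} J.~H. Siggers, R.~R. Kerswell and N.~J. Balmforth. Bounds on horizontal convection. \textit{J. Fluid Mech.}, 517:55--70, 2004.

\bibitem{WY} K.~B. Winters and W.~R. Young. Available potential energy and buoyancy variance in horizontal convection. \textit{J. Fluid Mech.}, 629:221--230, 2009.

\end{thebibliography}
\end{document}
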